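\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\tR}{\widetilde{\mathbb{R}}}
\newcommand{\tC}{\widetilde{\mathbb{C}}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\CPb}{\overline{\mathbb{C}P}{}^2}
\newcommand{\sxs}{S^2\!\times\!S^2}
\DeclareMathOperator{\SWF}{SWF}
\DeclareMathOperator{\Pin}{Pin}
\DeclareMathOperator{\id}{id}

\title[No fixed number of stabilizations is enough]{No fixed number of stabilizations is enough\\ for closed knotted surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

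\begin{document}

\begin{abstract}
For every $n$, we construct a compact, simply-connected 4-manifold (with nonempty boundary) containing a pair of exotically knotted 2-spheres that are still exotic after $n$ external and $n$ internal stabilizations. We also obtain exotic contractible 4-manifolds that survive $n$ stabilizations. Thus the number of summands in Wall's stabilization theorem has no universal bound for 4-manifolds with boundary.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

By a theorem of Wall \cite{Wal64}, homeomorphic closed, simply-connected smooth 4-manifolds become diffeomorphic after enough connected sums with $\sxs$, and the same holds in the presence of a homology sphere boundary. There are two parallel statements for \emph{exotically knotted} surfaces, meaning smooth surfaces that are topologically but not smoothly ambiently isotopic. In a simply-connected 4-manifold, such surfaces become smoothly isotopic after enough \emph{external stabilizations}, which add a copy of $\sxs$ to the ambient manifold away from the surfaces; see \cite{Per86,Qui86,GOP26}. They also become smoothly isotopic after enough \emph{internal stabilizations}, which add a handle to each surface \cite{BS16}. For us, an internal stabilization is a connected sum with an unknotted torus $T^2\subset S^4$.

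None of these results says how many stabilizations are needed. The internal number is now known to be unbounded, by work of Guth \cite{Gut26} for surfaces with boundary and of Auckly \cite{Auc23} for closed surfaces. Much less is known about sums with $\sxs$. One such sum is not always enough for diffeomorphisms \cite{Lin23}, for disconnected surfaces with boundary \cite{LM21}, or for contractible 4-manifolds \cite{Kan22}. Building on the last of these, Hayden, Kang, and Mukherjee \cite{HKM23} found exotically knotted 2-spheres in a 4-manifold with boundary that survive one stabilization of either kind. More recently, Kang, Park, and Taniguchi \cite{KPT25} found an exotic diffeomorphism that survives two stabilizations. To our knowledge, no exotic pair of compact simply-connected 4-manifolds, or of surfaces in such a manifold, was known to survive two sums with $\sxs$. We show that there is no bound at all.

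\begin{theorem}\label{thm:main}
For every $n\geq 0$, there is a compact, simply-connected smooth 4-manifold $Z$, bounded by a homology sphere, containing exotically knotted 2-spheres $S$ and $S'$ that remain exotic after any combination of at most $n$ external and at most $n$ internal stabilizations. In fact, for all $a,g\leq n$, the pairs
\[
\big(Z\# a(\sxs),\,S\# gT^2\big)\quad\text{and}\quad\big(Z\# a(\sxs),\,S'\# gT^2\big)
\]
are not diffeomorphic. The spheres have simply-connected complements, and their self-intersection number can be prescribed arbitrarily.
\end{theorem}

The same construction answers Kang's question \cite{Kan22} of whether a cork can survive two, or more generally $n$, stabilizations.

\begin{theorem}\label{thm:corks}
For every $n\geq 0$, there is a compact, contractible smooth 4-manifold $C$ with a boundary involution that does not extend to a diffeomorphism of $C\# n(\sxs)$. There are also homeomorphic compact, contractible smooth 4-manifolds $C_0$ and $C_1$ such that $C_0\# n(\sxs)$ and $C_1\# n(\sxs)$ are not diffeomorphic.
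\end{theorem}

Both theorems come from exchanging two copies of a homology sphere $Y$ in the boundary of a simply-connected spin 4-manifold. We take $Y$ to be a surgery on a Brunnian link with many components. The Brunnian property forces the $\Pin(2)$-equivariant Seiberg--Witten Floer spectra of $\pm Y$ to carry classes that imitate the generator for $S^3$ to high order. If the exchange extended after a few stabilizations, then a small multiple of such a class would persist to all orders. We rule this out by arranging for $Y$ to bound a spin 4-manifold that badly violates the $10/8$ inequality.

Several of the tools have precedents. Lin \cite{Lin23} showed that $\Pin(2)$-equivariant Bauer--Furuta invariants can detect exotic behavior after a stabilization. The K-theoretic estimate in Lemma~\ref{lem:bound} is a variant of those of Furuta \cite{Fur01} and Manolescu \cite{Man14}. Cutting along the neighborhood of a negative sphere to compare relative invariants, as in Lemma~\ref{lem:tower}, is a device used by Dai, Sasahira, and Stoffregen \cite{DSS23}. The passage from 4-manifolds to spheres by way of a non-spin summand follows \cite{HKM23}.

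\begin{remark}
\textbf{(a)} Our spheres are characteristic, as they must be: by \cite{AKMRS19}, homologous ordinary spheres with simply-connected complements are isotopic after one external stabilization. So that theorem fails for characteristic classes even if ``one'' is replaced by any other constant.
\textbf{(b)} The boundary of $Z$ is essential to our argument. We do not settle the corresponding questions for closed simply-connected 4-manifolds, even for $n=1$.
\textbf{(c)} Outside the simply-connected setting, and with isotopy replaced by equivalence, there are exotic surfaces that survive all stabilizations \cite{GK26}.
\end{remark}

\section{Some topological constructions}\label{sec:top}

All manifolds are compact, oriented, and smooth. A diffeomorphism is \emph{rel boundary} if it respects given identifications of the boundaries.

\subsection{A Brunnian link}
For an $N$-component link $L\subset S^3$ and $\varepsilon\in\{\pm1\}^N$, let $S^3_\varepsilon(L)$ be the result of surgery on $L$ with framings $\varepsilon$.

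\begin{lemma}\label{lem:link}
For every $N\geq3$, there is an $N$-component link $L\subset S^3$ such that
\begin{enumerate}
\item[(a)] every proper sublink of $L$ is an unlink, and
\item[(b)] each $S^3_\varepsilon(L)$ is a homology sphere bounding a simply-connected spin 4-manifold with $b^+=2^{N-1}$ and $\sigma=-16\cdot 2^{N-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Mark $N$ collinear points in a disk, and join them by segments to a point off their line. For $I\subset\{1,\dots,N\}$, let $c_I$ be the boundary of a regular neighborhood of the segments indexed by $I$. Let $\Delta_I$ be the pure braid given by a right-handed full twist on the strands enclosed by $c_I$, with $\Delta_I=1$ if $|I|\leq1$. The braids $\Delta_I$ and $\Delta_{I\setminus\{i\}}$ agree once the $i$th strand is deleted.

On the free group with generators $t_I$, define commuting idempotent endomorphisms $\rho_i$ by $\rho_i(t_I)=t_{I\setminus\{i\}}$. Following the usual recipe for Brunnian words, set
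\[
x_0=t_{\{1,\dots,N\}}^{\,16(-1)^{N+1}},\qquad x_i=x_{i-1}\,\rho_i(x_{i-1})^{-1}\quad(1\leq i\leq N).
\]
By induction, $\rho_l(x_i)=1$ for all $l\leq i$. Moreover, $x_N$ is a product, in some order, of one factor $t_I^{16}$ for each $I$ of odd size and one factor $t_I^{-16}$ for each $I$ of even size. Substitute $\Delta_I$ for $t_I$ in $x_N$, and let $L$ be the closure of the resulting braid. Since $\rho_i(x_N)=1$, deleting the $i$th strand leaves the trivial braid. This proves (a). In particular, all linking numbers vanish, so $S^3_\varepsilon(L)$ is a homology sphere.

For (b), begin with the closure $O$ of the trivial $N$-strand braid, with framings $\varepsilon$. For each nonempty $I$, add the following curves at the height prescribed by the word $x_N$:
\begin{itemize}
\item if $|I|$ is odd, sixteen parallel $(-1)$-framed copies of $c_I$;
\item if $|I|$ is even, one $0$-framed copy of $c_I$, together with a $(-16)$-framed meridian.
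\end{itemize}
The second configuration is equivalent to $\frac1{16}$-surgery on $c_I$. Twisting the new curves away therefore turns $O$ into $L$, and changes the $i$th framing by $16\sum_{I\ni i}(-1)^{|I|+1}=0$. So the diagram describes a 2-handlebody with boundary $S^3_\varepsilon(L)$ and intersection form
\[
\operatorname{diag}(\varepsilon)\ \oplus\ 16\cdot2^{N-1}\langle-1\rangle\ \oplus\ (2^{N-1}-1)\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
The total linking number of $O$ with $c_I$ is $|I|$, so $O$ is a characteristic sublink of the diagram. It is also a $(\pm1)$-framed unlink. Blowing it down leaves a simply-connected spin 4-manifold with $b^+=2^{N-1}-1$ and $\sigma=-16\cdot2^{N-1}$. Now add one copy of $\sxs$.
\end{proof}

For $0\leq i\leq N$, let $Y_i$ be the surgery on $L$ with framing $-1$ on the first $i$ components and $+1$ on the others. By (b), each $Y_i$ has Rokhlin invariant zero. By (a), we can blow down all components except the $i$th to get a knot $K_i\subset S^3$ with
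\begin{equation}\label{eq:knots}
Y_{i-1}=S^3_{+1}(K_i),\qquad Y_i=S^3_{-1}(K_i)\qquad(1\leq i\leq N).
\end{equation}

\subsection{Exchanging two boundary components}\label{subsec:swap}
Let $Y=S^3_{+1}(K)$ for a knot $K$, and let $X$ be the trace of this surgery. The manifold $U=(-X)\# X$ is a simply-connected cobordism from $Y$ to $Y$, in which the cores of the two 2-handles form a sphere $F$ of square zero. Turning the handle of $X$ upside down shows that $U$ is the result of surgery on a loop $\gamma\subset Y\times[0,1]$, with belt sphere $F$. Let $V$ be the result of surgery on $\gamma$ with the other framing, that is, the Gluck twist of $U$ along $F$.

The manifold $V$ is simply-connected with $b^+=1$ and $\sigma=0$. It is spin, because the spin structure on $Y\times[0,1]$ extends over one of the two surgeries and $U$ is not spin. Since $\gamma$ is null-homologous, the belt sphere in $V$ has nonzero rational homology class. Set
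\[
W=V\# V,\qquad \partial W=(-Y\sqcup Y)\sqcup(-Y\sqcup Y).
\]
Let $\tau\colon\partial W\to\partial W$ be the involution that exchanges the two copies of $Y$ and fixes the two copies of $-Y$ pointwise.

\begin{lemma}\label{lem:blowup}
The map $\tau$ extends to a diffeomorphism of $W\#\CPb$ that fixes the homology class of the exceptional sphere $E$.
\end{lemma}

\begin{proof}
Recall that blowing down the $(-1)$-sphere $F\# E\subset U\#\CPb$ yields the Gluck twist along $F$ (cf.\ \cite[\S5.2]{GS99}). Indeed, draw $F$ as a $0$-framed unknot and slide it over a disjoint $(-1)$-framed unknot. Blowing down the slid curve restores the original diagram, with a full twist added to the strands through the $0$-framed unknot. Applying this twice gives a diffeomorphism rel boundary
\[
(W\#\CPb,\,E)\ \cong\ (U\# U\#\CPb,\,F\# F\# E).
\]
The manifold on the right is the connected sum of two copies of $X$, two copies of $-X$, and $\CPb$. The sphere represents the sum of generators of the second homology of the five summands. So the diffeomorphism that exchanges the two copies of $X$ has the required properties.
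\end{proof}

\subsection{From relative to absolute}
As in \cite{Kan22,HKM23}, we remove boundary conditions using the following result of Akbulut and Ruberman.

\begin{lemma}[{\cite[\S3, proof of Theorem A]{AR16}}]\label{lem:AR}
For every closed connected 3-manifold $B$, there is a homology cobordism $H$ from $B$ to a 3-manifold $B'$ such that
\begin{enumerate}
\item[(a)] $\pi_1(B)\to\pi_1(H)$ is an isomorphism,
\item[(b)] $H\cup_{B'}H'\cong B\times[0,1]$ rel boundary for some cobordism $H'$, and
\item[(c)] every diffeomorphism of $B'$ extends to one of $H$ that is the identity on $B$.
\end{enumerate}
\end{lemma}

Suppose $X_0$ and $X_1$ have boundary $B$. By (c), any diffeomorphism $X_0\cup H\to X_1\cup H$ can be made the identity on $B'$ by composing with a diffeomorphism supported in $H$. By (b), it then gives a diffeomorphism $X_0\to X_1$ rel boundary. The same applies to pairs, when $X_0$ and $X_1$ contain closed surfaces.

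\section{Some Floer-theoretic constructions}\label{sec:floer}

\subsection{Connective K-theory}
Let $G=\Pin(2)=S^1\cup jS^1\subset\HH$. Write $\tR$ for the sign representation of $G/S^1=\Z/2$, write $\tC$ for its complexification, and let $e\colon S^0\to S^{\tR}$ be the inclusion. Let $ku$ be 2-completed connective complex K-theory. Its coefficient ring is $\Z_2[\beta]$, where $\Z_2$ denotes the 2-adic integers and $\beta$ has cohomological degree $-2$. For a finite $G$-spectrum $A$ and a finite $G$-complex $\Theta$, set
\[
h^*(A)=ku^*(EG_+\wedge_G A),\qquad h^*(\Theta;A)=h^*(\Theta_+\wedge A),\qquad h^*(\Theta)=h^*(\Theta;S^0).
\]
We suppress the Thom isomorphisms for complex representations. Let $R=h^*(S^0)=ku^*(BG)$, and let $w\in R^2$ and $z\in R^4$ be the Euler classes of $\tC$ and $\HH$. We write $\doteq$ for equality up to a unit of $R^0$.

Let $\Theta_l$ be the unit sphere in $\tR^l$. Since $\Theta_1=G/S^1$, the group $h^*(\Theta_1;A)$ is the $S^1$-equivariant Borel cohomology of $A$. It has an involution $y\mapsto\bar y$ induced by the antipodal map of $\Theta_1$. Put $R_1=h^*(\Theta_1)=ku^*(BS^1)$. This is a domain in which $z$ is nonzero and $w$ is zero.

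\begin{lemma}\label{lem:ring}
\leavevmode
\begin{enumerate}
\item[(a)] The ring $R$ is Noetherian and concentrated in even degrees. The class $z$ is not a zero divisor, and any element of $R$ killed by a power of $w$ is killed by $w$.
\item[(b)] The degree zero part of $R[z^{-1}]$ is $R^0$.
\item[(c)] There is a ring homomorphism $\chi\colon R\to\Z_2$ with $\chi(w)=\chi(z)=2$. An element $u\in R^0$ is a unit if and only if $\chi(u)$ is odd, if and only if $u$ restricts to a unit of $R_1^0$.
\item[(d)] $H^l(\Z/2;R_1^{1-l})=0$ for all $l\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The fibration $\mathbb{R}P^2\to BG\to\HH P^\infty$ gives $H^*(BG;\Z)=\Z[z,w]/(2w,w^2)$. This lies in even degrees, so the Atiyah--Hirzebruch spectral sequence for $R$ collapses. Hence $R$ is even, and setting $\beta=1$ embeds each $R^{2i}$ in $K^0(BG;\Z_2)$, isomorphically for $i\leq0$. The representation ring of $G$ is generated by $t=2-[\HH]$ and $\omega=1-[\tC]$, subject to $\omega^2=\omega t=2\omega$; see \cite{Man14}. By the completion theorem \cite{AS69},
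\[
R^0=K^0(BG;\Z_2)=\Z_2[[t]]\oplus\Z_2\,\omega,\qquad t=\beta^2z,\quad\omega=\beta w.
\]
Neither $t$ nor $2$ is a zero divisor here, and $\omega^l=2^{l-1}\omega$. This proves the second sentence of (a).

The spectral sequence also shows that $z\colon R^i\to R^{i+4}$ is an isomorphism for $i\geq0$, and that $R^2=wR^0+\beta R^4$. This proves (b). It also shows that $R$ is generated over $R^0$ by $\beta,w,z$, so $R$ is Noetherian.

Let $\chi$ be the character at $j$, given by $\beta\mapsto1$ and $t,\omega\mapsto2$. The ring $R^0$ is local with maximal ideal $(2,t,\omega)$. Both $\chi$ and the restriction to $R_1^0=\Z_2[[\theta-1]]$ are local homomorphisms, where $\theta$ is the standard character of $S^1$. This proves (c).

In (d), the coefficients vanish for even $l$. For odd $l$, they are $R_1^0$ with $\bar\theta=\theta^{-1}$, and we must show that any $y$ with $y+\bar y=0$ has the form $x-\bar x$. The ring $R_1^0$ is free over $\Z_2[[t]]$ on $1$ and $\theta$, where $t=2-\theta-\theta^{-1}$. Write $y=y_0+y_1\theta$. Then $2y_0+(2-t)y_1=0$, so $y_1=2y_2$ for some $y_2\in\Z_2[[t]]$, and $y=y_2\theta-y_2\bar\theta$.
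\end{proof}

Part (b) fails in periodic K-theory, which is why we use the connective theory. Since $\Theta_{2r}$ is the unit sphere in $\tC^r$, there is an $R$-linear Gysin sequence
\begin{equation}\label{eq:gysin}
\cdots\to h^{*-2r}(A)\xrightarrow{\,w^r\,}h^*(A)\to h^*(\Theta_{2r};A)\xrightarrow{\ \partial\ }h^{*+1-2r}(A)\xrightarrow{\,w^r\,}\cdots.
\end{equation}
For $A=S^0$, this and Lemma~\ref{lem:ring}(a) give
\begin{equation}\label{eq:sphere}
h^{\mathrm{even}}(\Theta_{2r})=R/w^rR,\qquad w\cdot h^{\mathrm{odd}}(\Theta_{2r})=0.
\end{equation}

\subsection{Floer spectra}
We use the following properties of Manolescu's Floer spectra and the relative Bauer--Furuta invariants. For (F1) and (F2), see \cite{Man03,Man14,Man16,Kha15,KLS23}. We fix a metric on each 3-manifold.

\begin{enumerate}
\item[(F1)] A spin rational homology sphere $Y$ has a $G$-equivariant Floer spectrum $\SWF(Y)$, in which formal suspensions by rational multiples of $\HH$ are allowed. For a disjoint union one takes the smash product, and $\SWF(S^3)=\SWF(\emptyset)=S^0$. If $Y$ is a union of homology spheres with Rokhlin invariant zero, then $\SWF(Y)$ is a finite $G$-spectrum, obtained from a sphere $S^{-\nu\HH}$ with $\nu\in\Z$ (the reducible locus) by attaching free $G$-cells.

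\item[(F2)] Let $X$ be a connected spin cobordism with $b_1(X)=0$ between (possibly empty) unions $Y,Y'$ of rational homology spheres. There is a stable $G$-map
\[
\Psi_X\colon S^{-\frac{\sigma(X)}{16}\HH}\wedge\SWF(Y)\to S^{b^+(X)\tR}\wedge\SWF(Y').
\]
Up to linear automorphisms of $\tR^{b^+(X)}$, it is invariant under spin diffeomorphisms rel boundary. On $S^1$-fixed points, it is induced by a linear injection with cokernel $\tR^{b^+(X)}$. A spin$^c$ structure gives an analogous $S^1$-map, with $\frac18(c_1^2-\sigma)\mathbb{C}$ in place of $-\frac1{16}\sigma\HH$, and for a spin structure this underlies the $G$-map.

\item[(F3)] The $S^1$-maps compose when cobordisms are glued along a rational homology sphere \cite{Man07}, \cite[Theorem~1.5]{KLS23}. For spin cobordisms, $\Psi_{X\# X'}=\Psi_X\wedge\Psi_{X'}$ as $G$-maps.

\item[(F4)] If $X$ contains a sphere of square zero with nonzero rational homology class, then $\Psi_X$ is null-homotopic as an $S^1$-map \cite[Corollary~1.9]{KLS23}.
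\end{enumerate}

The second part of (F3) is the standard $G$-equivariant form of Bauer's connected sum formula \cite{Bau04}, that is, of gluing along $S^3$, where the homotopies in the proof commute with $j$; compare \cite{Lin23,KPT25}. It is the only $G$-equivariant gluing result that we use.

Let $A=\SWF(Y)$, with $Y$ as in the last sentence of (F1). Since $z$ acts nilpotently on the cohomology of a finite free $G$-spectrum, restricting to $S^{-\nu\HH}$ and multiplying by $z^{-\nu}$ defines a degree-preserving isomorphism
\[
\lambda\colon h^*(\Theta;A)[z^{-1}]\xrightarrow{\ \cong\ }h^*(\Theta)[z^{-1}].
\]
It is $h^*(\Theta)$-linear, natural in $\Theta$, and compatible with products. If $X$ is a spin cobordism between two such 3-manifolds with $b_1=0$, $b^+=2k$, and $\sigma=-16m$, then the description of the fixed points in (F2) gives
\begin{equation}\label{eq:fixed}
z^m\,\lambda\circ\Psi_X^*\ \doteq\ w^k\lambda.
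\end{equation}
We call a class $b\in h^0(\Theta_l;A)$ \emph{unimodular} if $\lambda(b|_{\Theta_1})$ is a unit of $R_1^0$. A spin filling limits which multiples of such a class can come from $h^*(A)$.

\begin{lemma}\label{lem:bound}
Suppose a homology sphere $Y$ bounds a spin 4-manifold $X$ with $b_1=0$, $b^+=2k$, and $\sigma=-16m$, where $m\geq0$. Let $A=\SWF(Y)$, let $b\in h^0(\Theta_{2r};A)$ be unimodular, and let $0\leq c<r$. If $w^cb$ is the restriction of a class in $h^*(A)$, then $m\leq k+c$.
\end{lemma}

\begin{proof}
Let $y\in h^{2c}(A)$ restrict to $w^cb$. By \eqref{eq:sphere}, $\lambda(b)$ is the image of some $u_0\in R[z^{-1}]$ of degree zero, and $\lambda(y)=w^cu_0+w^ru_1$ for some homogeneous $u_1\in R[z^{-1}]$. Thus $\lambda(y)=w^cu$, where $u=u_0+w^{r-c}u_1$ has degree zero. By Lemma~\ref{lem:ring}(b), $u$ lies in $R^0$. Its restriction to $R_1^0$ is $\lambda(b|_{\Theta_1})$, so $u$ is a unit. Now \eqref{eq:fixed} gives $z^m\Psi_X^*(y)\doteq w^{k+c}$ in $R[z^{-1}]$, and hence in $R$. Applying $\chi$ shows that $2^m$ divides $2^{k+c}$.
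\end{proof}

\subsection{Unimodular classes from the Brunnian property}
We return to the homology spheres $Y_0,\dots,Y_N$ of \S\ref{sec:top}, and write $A_i=\SWF(Y_i)$.

\begin{lemma}\label{lem:tower}
For $0\leq i\leq N-2$, there is a unimodular class in $h^0(\Theta_{N-i};A_i)$. For $2\leq i\leq N$, there is a unimodular class in $h^0(\Theta_i;\SWF(-Y_i))$.
\end{lemma}

\begin{proof}
We first construct $G$-maps $f_i\colon A_{i-1}\to A_i$ that factor $S^1$-equivariantly through $S^0$. By \eqref{eq:knots}, there are 2-handle cobordisms $Y_{i-1}\to S^3\to Y_i$, each with intersection form $\langle-1\rangle$. In their union, the two cores form a sphere $\Sigma$ of square $-2$ whose class is primitive and characteristic. Give the union the spin$^c$ structure with $c_1$ dual to $[\Sigma]$. On each half we have $c_1^2=\sigma=-1$, so we obtain $S^1$-maps
\[
A_{i-1}\xrightarrow{\ p_i\ }S^0\xrightarrow{\ q_i\ }A_i
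\]
of degree $\pm1$ on fixed points.

Let $D$ be a tubular neighborhood of $\Sigma$. The exterior of $\Sigma$ is spin, with $H_1=0$, $b^+=0$, and $\sigma=-1$. Its second cohomology is torsion-free, so our spin$^c$ structure restricts there to the spin structure. The induced spin structure on $\partial D\cong\mathbb{R}P^3$ is the one that does not extend over $D$, and its Floer spectrum is $S^{-\frac1{16}\HH}$ by the standard calculation for lens spaces \cite{Man03,Man07}. Viewed as a cobordism from $Y_{i-1}\sqcup\partial D$ to $Y_i$, the exterior therefore induces a $G$-map $f_i\colon A_{i-1}\to A_i$, since the two fractional suspensions cancel. The invariant of $D$ is an $S^1$-equivariant self-map of $S^{-\frac18\mathbb{C}}$ of degree $\pm1$ on fixed points, so it is $\pm\id$. By (F3), $f_i=\pm q_ip_i$ as an $S^1$-map.

Choose the sign of $g_i=\pm p_i^*(1)\in h^0(\Theta_1;A_{i-1})$ so that $\lambda(g_i)=1$. For $y\in h^*(\Theta_1;A_i)$, we have $\lambda(y)=\pm q_i^*(y)\in R_1$. After changing the sign of $f_i$ if necessary, we get
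\[
f_i^*(y)=\lambda(y)\,g_i .
\]
Both $f_i^*$ and $\lambda$ commute with the involution. So for $i<N$, we have $g_i=f_i^*(g_{i+1})$ and $\bar g_i=f_i^*(\bar g_{i+1})=g_i$. Hence, for $i<N$, the image of $f_i^*$ in $h^*(\Theta_1;A_{i-1})$ is $R_1g_i$, which is isomorphic to $R_1$ as a $\Z/2$-module.

We now prove the first claim by downward induction on $i$, using obstruction theory. The spaces $\Theta_1\subset\Theta_2\subset\cdots$ are the skeleta of $E(\Z/2)$, and $\Theta_{l+1}/\Theta_l=(\Theta_1)_+\wedge S^l$. The obstruction to extending $b\in h^0(\Theta_l;A)$ over $\Theta_{l+1}$ is its coboundary $\delta b\in h^{1-l}(\Theta_1;A)$. This is an $l$-cocycle in the periodic complex that computes $H^*(\Z/2;h^{1-l}(\Theta_1;A))$. Adding to $b$ a class pulled back from $\Theta_l/\Theta_{l-1}$ changes $\delta b$ by an arbitrary coboundary of that complex.

For $i=N-2$, the class $g_{N-1}$ is invariant, so it extends over $\Theta_2$. Suppose that $b\in h^0(\Theta_l;A_i)$ is unimodular, where $l=N-i\geq2$ and $i\geq1$. Then $f_i^*b$ is unimodular, and $\delta f_i^*b=f_i^*\delta b$ is a cocycle with values in $R_1^{1-l}g_i$. By Lemma~\ref{lem:ring}(d), it is a coboundary. So we can alter $f_i^*b$, without changing its restriction to $\Theta_{l-1}\supset\Theta_1$, to a class that extends over $\Theta_{l+1}$. The extension is a unimodular class in $h^0(\Theta_{l+1};A_{i-1})$, which completes the induction.

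The argument used only \eqref{eq:knots} and the vanishing of the Rokhlin invariants. Passing to mirror images, it applies equally to the sequence $-Y_N,\dots,-Y_0$. This gives the second claim.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Fix $r\geq3$, take $N=4r$, and set
\[
Y=Y_{2r},\qquad A=\SWF(Y),\qquad A^-=\SWF(-Y),\qquad\Theta=\Theta_{2r}.
\]
By \eqref{eq:knots}, $Y$ is $(+1)$-surgery on a knot, so we may form $V$, $W$, and $\tau$ as in \S\ref{subsec:swap}. We can view $V$ as a cobordism either from $Y$ to $Y$ or from $\emptyset$ to $-Y\sqcup Y$. We begin by dividing its invariant by $e$.

\begin{lemma}\label{lem:divide}
The invariants of these two cobordisms have the form $e\wedge f$ and $e\wedge\eta$, where $f\colon A\to A$ and $\eta\colon S^0\to A^-\wedge A$ are $G$-maps with $\lambda\circ f^*\doteq\lambda$ and $\eta^*\doteq\lambda$.
\end{lemma}

\begin{proof}
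Regard $\Psi_V$ as a map $S^{-\tR}\wedge A\to A$, and consider the cofiber sequence
\[
(G/S^1)_+\wedge S^{-\tR}\wedge A\longrightarrow S^{-\tR}\wedge A\xrightarrow{\ e\ }A.
\]
The restriction of $\Psi_V$ to the first term is adjoint to the underlying $S^1$-map of $\Psi_V$. This vanishes by (F4), applied to the belt sphere. So $\Psi_V=e\wedge f$ for some $f$. After inverting $z$, the map $f^*$ is an endomorphism of a free module of rank one, so Lemma~\ref{lem:ring}(b) gives $\lambda\circ f^*=u\lambda$ for some $u\in R^0$. On $S^1$-fixed points, the map $e\wedge e\wedge f=e\wedge\Psi_V$ is induced by a linear injection with cokernel $\tC$. As in \eqref{eq:fixed}, this gives $wu\doteq w$. Hence $\chi(u)$ is odd and $u$ is a unit. The argument for $\eta$ is identical.
\end{proof}

By linearity, the same identities hold over each $\Theta_l$. In particular, $f^*$ preserves unimodularity. The next statement is the key step. It allows more general summands than $\sxs$ so that we can treat internal stabilizations at the same time.

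\begin{proposition}\label{prop:key}
Let $P$ and $P'$ be closed, simply-connected spin 4-manifolds with signature zero and $b^+(P)=b^+(P')\leq2r-6$. Then $\tau$ does not extend to a diffeomorphism $W\# P\to W\# P'$.
\end{proposition}

\begin{proof}
Suppose that it does. By adding copies of $\sxs$, we may assume that $b^+(P)=b^+(P')=2r-6$. By \eqref{eq:fixed}, smashing with $\Psi_P$ or $\Psi_{P'}$ then acts in cohomology as a unit times $w^{r-3}$. View $W$ as a cobordism from $Y$ to $-Y\sqcup Y\sqcup Y$, so that $\tau$ exchanges the last two components. By (F3) and Lemma~\ref{lem:divide},
\[
\Psi_W=e\wedge e\wedge\eta\wedge f\colon\ A\longrightarrow S^{\tC}\wedge A^-\wedge A\wedge A.
\]

Lemma~\ref{lem:tower} provides unimodular classes $b\in h^0(\Theta;A)$ and $b^-\in h^0(\Theta;A^-)$. For $y\in h^*(\Theta;A)$, write
\[
\langle y\rangle=\eta^*(b^-\times y)\in h^*(\Theta),
\]
where products are taken over the diagonal of $\Theta$. The class $\langle b\rangle$ restricts to a unit over $\Theta_1$, so it is a unit by \eqref{eq:sphere} and Lemma~\ref{lem:ring}(c).

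By assumption, the invariants of $W\# P$ and $W\# P'$ differ by exchanging the two factors of $A$ in the target. Pulling back $b^-\times b\times y$ therefore gives
\begin{equation}\label{eq:swap}
w^{r-2}\,\langle b\rangle\,f^*y\ \doteq\ w^{r-2}\,\langle y\rangle\,f^*b\qquad\text{for all }y\in h^*(\Theta;A).
\end{equation}
Two ambiguities have been ignored here, and both are harmless. A linear automorphism of $\tR^{2r-4}$ contributes a unit of $R^0$. A spin lift of the diffeomorphism may differ from the given identification by $-1\in G$ on some boundary components, but this central element acts trivially on $h^*(\Theta;A)$ and $h^*(\Theta;A^-)$.

If $y$ has odd degree, then $w\langle y\rangle=0$ by \eqref{eq:sphere}. So \eqref{eq:swap} shows that $w^{r-1}f^*$ vanishes on $h^{\mathrm{odd}}(\Theta;A)$. By the exactness of \eqref{eq:gysin}, it follows that
\[
w^{r-1}f^*\big(h^{\mathrm{odd}}(A)\big)\subset w^r\,h^{\mathrm{odd}}(A).
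\]
Let $\mathcal T\subset h^{\mathrm{odd}}(A)$ be the submodule of elements killed by some power of $w$. If $w^rx\in\mathcal T$, then $x\in\mathcal T$, so $f^*(w^{r-1}\mathcal T)\subset w^r\mathcal T$. Iterating, we find that
\[
(f^*)^l(w^{r-1}\mathcal T)\subset w^{r-1+l}\,\mathcal T\qquad\text{for all }l\geq0.
\]
The $R$-module $h^*(A)$ is finitely generated, by (F1) and because $h^*(G_+)=\Z_2[\beta]$ is a quotient of the Noetherian ring $R$. So $\mathcal T$ is finitely generated, and the right-hand side vanishes for large $l$.

Fix such an $l$ and put $b'=(f^*)^lb$, which is again unimodular. The class $\partial b$ lies in $\mathcal T$, so
\[
\partial(w^{r-1}b')=(f^*)^l(w^{r-1}\partial b)=0.
\]
Hence $w^{r-1}b'$ is the restriction of a class in $h^*(A)$. Applying Lemma~\ref{lem:bound} to the filling in Lemma~\ref{lem:link}(b), we conclude that $2^{4r-1}\leq2^{4r-2}+r-1$. This is false.
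\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $d$ be the desired self-intersection number. Choose a connected sum $M$ of copies of $\CP^2$ and $\CPb$ with signature $d$ and at least one $\CPb$ summand. Let $S\subset M$ be the connected sum of one projective line from each summand. This sphere is characteristic and has square $d$. It meets another sphere transversely in one point, so its complement is simply-connected. Choose $r$ with $2r-6\geq b_2(M)+4n$, and let $W$ be as above.

\smallskip
\noindent\emph{The spheres.} Set $Z_0=W\# M$, and let $M^\circ\supset S$ be the punctured copy of $M$ in $Z_0$. By Lemma~\ref{lem:blowup}, $\tau$ extends to a diffeomorphism $\tilde\tau$ of $Z_0$ that fixes each class in $H_2(M)$. Put $S'=\tilde\tau(S)$.

To make the boundary connected, choose three disjoint arcs in $Z_0\setminus M^\circ$ joining the four boundary components. Since $Z_0$ is simply-connected, their preimages under $\tilde\tau$ can be isotoped off $M^\circ$ rel endpoints. So after an isotopy of $\tilde\tau$ rel boundary, the arcs also miss $\tilde\tau(M^\circ)$. Removing open neighborhoods of the arcs leaves a simply-connected manifold $Z_1$ with $H_2(Z_1)=H_2(Z_0)$, bounded by a homology sphere. Let $Z=Z_1\cup H$, with $H$ as in Lemma~\ref{lem:AR}. Then $Z$ is simply-connected, as are the complements of $S$ and $S'$.

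\smallskip
\noindent\emph{The topological isotopy.} Let $W_1$ and $W_1'$ be obtained from $Z_1$ by replacing $M^\circ$ and $\tilde\tau(M^\circ)$, respectively, with a 4-ball. These smooth manifolds are simply-connected and have the same homology sphere boundary. Both of their intersection forms are identified with $H_2(M)^\perp\subset H_2(Z_1)$. By \cite{Fre82,Boy86}, this identification is induced by a homeomorphism $W_1\to W_1'$ rel boundary, and by \cite{FQ90} we may assume that it matches the two 4-balls. Gluing in $\tilde\tau|_{M^\circ}$ gives a homeomorphism of $Z_1$ that takes $S$ to $S'$ and is the identity on $\partial Z_1$ and on $H_2(Z_1)$. Since the boundary is a homology sphere, any such homeomorphism is isotopic to the identity rel boundary \cite{Per86,Qui86,OP25}. So $S$ and $S'$ are topologically isotopic in $Z$, and they remain so after stabilization.

\smallskip
\noindent\emph{The smooth obstruction.} Suppose the stabilized pairs are diffeomorphic for some $a,g\leq n$. By Lemma~\ref{lem:AR}, there is a diffeomorphism of $Z_1\# a(\sxs)$ rel boundary taking $S\# gT^2$ to $S'\# gT^2$. Fill the arcs back in and compose with $\tilde\tau^{-1}$. We obtain a diffeomorphism of $W\# M\# a(\sxs)$ that extends $\tau$ and preserves $S\# gT^2$. We may assume that it preserves a tubular neighborhood of this surface. It then restricts to a diffeomorphism of $W\# Q$, where $Q$ is the exterior of $S\# gT^2$ in $M\# a(\sxs)$. Let $\varphi$ be its restriction to $\partial Q$, and set
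\[
P=Q\cup_{\id}(-Q),\qquad P'=Q\cup_\varphi(-Q).
\]
Extending by the identity on $-Q$ gives a diffeomorphism $W\# P\to W\# P'$ that extends $\tau$.

The manifold $Q$ is simply-connected and spin, and it has connected boundary. So $P$ and $P'$ are simply-connected, and the double $P$ is spin with signature zero. The Euler characteristic of $Q$ is $b_2(M)+2a+2g$, whence
\[
b^+(P)=b_2(M)+2a+2g-1\leq2r-6.
\]
Since $W\# P'\cong W\# P$, the manifold $P'$ is also spin, with the same signature and $b^+$. This contradicts Proposition~\ref{prop:key}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:corks}]
Let $W_1$ and $W_1'$ be as in the preceding proof. There is no diffeomorphism rel boundary between $W_1\# n(\sxs)$ and $W_1'\# n(\sxs)$. Otherwise, filling in the arcs and composing with $\tilde\tau^{-1}$ would extend $\tau$ over $W\# n(\sxs)$, contrary to Proposition~\ref{prop:key}.

On the other hand, $W_1$ and $W_1'$ are homeomorphic, simply-connected, and bounded by a homology sphere. By the relative form \cite[Theorem~1.16]{MS21} of the cork theorem \cite{CFHS96,Mat96}, there is a compact contractible submanifold $C\subset W_1$ with a boundary involution $\iota$ such that regluing $C$ by $\iota$ turns $W_1$ into $W_1'$, up to diffeomorphism rel boundary. It follows that $\iota$ does not extend over $C\# n(\sxs)$.

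Finally, apply Lemma~\ref{lem:AR} to $\partial C$, and set $C_0=C\cup_{\id}H$ and $C_1=C\cup_\iota H$. These manifolds are contractible, and they are homeomorphic by \cite{Fre82}. A diffeomorphism between their $n$-fold stabilizations would give an extension of $\iota$ over $C\# n(\sxs)$, so there is none.
\end{proof}

\end{document}
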